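# Multiplicity one for (Sp₂ₘ₊₂ₙ, Sp₂ₘ × Sp₂ₙ) over p-adic fields, and a counterexample to the regularity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(\mathrm{Sp}_{2m+2n},\mathrm{Sp}_{2m}\times\mathrm{Sp}_{2n})$ is a Gelfand pair over every p-adic field. The main step determines the invariant distributions that are supported, together with their Fourier transforms, on the nilpotent cone. We also show that the regularity conjecture of Aizenbud and Gourevitch, recently proved over $\mathbb C$, is false over every p-adic field.

## 1. Introduction

Let $F$ be a non-Archimedean local field of characteristic zero, with integers $\mathfrak o$ and uniformizer $\varpi$. The residue characteristic is arbitrary. Write $x^*$ for the symplectic adjoint, and put $\Delta(r)=r(r+1)/2$.

**Theorem 1.** Let $V_1,V_2$ be symplectic spaces over $F$. Every irreducible smooth representation $\pi$ of $\mathrm{Sp}(V_1\oplus V_2)$ satisfies
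$$\dim\mathrm{Hom}_{\mathrm{Sp}(V_1)\times\mathrm{Sp}(V_2)}(\pi,\mathbb C)\le1.$$

Let $V$ be symplectic of dimension $2n>0$. The group $\mathrm{Sp}(V)^2$ acts on $\mathrm{End}(V)$ by left and right multiplication. Put $\mathcal N=\{x: x^*x\text{ is nilpotent}\}$.

**Theorem 2.** Every $\mathrm{Sp}(V)^2$-invariant distribution on $\mathrm{End}(V)$ is invariant under $x\mapsto x^*$.

**Theorem 3.** Let $\mathcal B_n$ be the space of $\mathrm{Sp}(V)^2$-invariant distributions $T$ such that $T$ and its Fourier transform are supported on $\mathcal N$. Then $\dim\mathcal B_n=1$ if $n$ is a triangular number, and $\mathcal B_n=0$ otherwise. If $T\in\mathcal B_n$ is nonzero, then $T(f_0)\ne0$, where $f_0$ is the characteristic function of $\mathrm{Mat}_{2n}(\mathfrak o)$ in a symplectic basis.

A symmetric pair $(G,H=G^\theta)$ is *good* if $g\mapsto\theta(g^{-1})$ preserves every closed $H$-double coset. It is a *GK-pair* if this map fixes every bi-$H$-invariant distribution. Aizenbud and Gourevitch conjectured, over local fields of characteristic zero, that every good pair is a GK-pair and that every symmetric pair is *regular* [AG1, §7.5, Conjectures 3 and 4]. All we need about regularity is that Conjecture 4 implies Conjecture 3 [AG1, Theorem 7.4.5].

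**Theorem 4.** There is an involution $\theta$ of $G=\mathrm{GSp}_4$ such that $(G,G^\theta)$ is good, but some irreducible unitary representation of $G(F)$ has two linearly independent $G^\theta(F)$-invariant functionals. Hence both conjectures are false over $F$.

### Previous results

Over p-adic fields, multiplicity one is known for $(\mathrm{GL}_{2n},\mathrm{Sp}_{2n})$ [HR], for $(\mathrm{GL}_{m+n},\mathrm{GL}_m\times\mathrm{GL}_n)$ [JR], and for $(\mathrm{Sp}_{4n}(F),\mathrm{Sp}_{2n}(E))$ with $E/F$ quadratic [Z]. Regularity is known for the orthogonal and unitary analogues of our pair [AG2] and for all "nice" pairs [A]. Our pair is not covered by these results. Even over $\mathbb C$, it was one of the families left open by Rubio's reduction [R].

In 2026, Li–Xiao–Yu [LXY] and Ge [G1] proved regularity over $\mathbb C$, including the complex versions of Theorems 1 and 2. Their proofs apply differential operators to Gaussian test functions, a tool with no p-adic counterpart. To my knowledge, Theorems 1–3 are new apart from cases of small rank, and Theorem 4 is new. We do not treat $F=\mathbb R$.

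### Method

We build on Ge's proof of multiplicity one for two spherical pairs [G2]. That proof combines descent, support on a null cone before and after Fourier transform, the geometry of quiver representations, and a residue obstruction on a space of square matrices. The bound is then transferred by theta correspondence.

In [G2] the null cone lies in an odd-dimensional space, so homogeneity forces vanishing. Here the space is even-dimensional and $\mathcal B_n$ can be nonzero. We instead transfer the *distributions* by theta correspondence to a Grassmannian whose points are modules over the Kronecker quiver. Weight computations (§§3–4) and the residue obstruction (§5) then leave at most one distribution.

The oscillating test functions in §§3–4 are in the spirit of Rodier, Mœglin–Waldspurger and [A].

## 2. Notation and quoted results

Let $V$ be symplectic of dimension $2q$. Let $\mathfrak p=\mathfrak p(V)$ be the space of self-adjoint operators, with pairing $\langle X,Y\rangle=\frac12\mathrm{tr}(XY)$. Fix an additive character $\psi$ of conductor $\mathfrak o$.

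**(Q1)** Two elements of $\mathfrak p$ are $\mathrm{Sp}(V)$-conjugate if and only if they are similar, and their Jordan blocks occur in pairs (see [HR]). Thus nilpotent orbits in $\mathfrak p$ are indexed by partitions of $q$. Also, the $\mathrm{Sp}(V)^2$-orbit of an invertible $x$ is determined by the similarity class of $x^*x$.

**(Q2)** We use Bernstein's localization principle and Frobenius descent [B, §§1.4–1.5]. We also use two results of Gelfand and Kazhdan.

- If an algebraic involution normalizes an algebraic group action and preserves every orbit, then it fixes every invariant distribution [BZ, §6].
- Suppose an anti-involution of $G$ preserves a unimodular subgroup $H$ and fixes all bi-$H$-invariant distributions. Then $\dim\mathrm{Hom}_H(\pi,\mathbb C)\cdot\dim\mathrm{Hom}_H(\pi^\vee,\mathbb C)\le1$ for irreducible $\pi$ [P, Lemma 4.2].

Give $F^2$ a symplectic basis $e_1,e_2$. Then $W=V\otimes F^2$ is a split quadratic space on which $\Gamma=\mathrm{Sp}(V)\times\mathrm{SL}_2(F)$ acts. Let $\Lambda(V)$ be the variety of maximal isotropic subspaces $L\subset W$, which we call Lagrangians. It has two components $\Lambda^\epsilon$, where $\epsilon=\dim(L\cap V\otimes e_1)\bmod2$.

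Let $\mathcal L^a$ be the equivariant line bundle on $\Lambda(V)$ for which the stabilizer of $L$ acts on the fibre by $|\det(g|_L)|^a$. Let $J_q^\epsilon(a)$ be the $\mathrm{SO}(W)$-module of its smooth sections on $\Lambda^\epsilon$. Densities correspond to $a=2q-1$.

**(Q3)** For an integer $q\le a\le2q-1$, the module $J_q^\epsilon(a)$ is a nonsplit extension of length two, and its irreducible quotient is spherical ([W]; see also [BJ]).

The contragredient $J_q^\epsilon(2q-1-a)$ is induced from associate data. So it has the same two factors, in the opposite order. The Satake exponents $a,a-1,\dots,a-2q+1$ include $0$, so the spherical factor does not depend on $\epsilon$.

For $Y\in\mathfrak p$, let $n(Y)$ fix $V\otimes e_1$ and send $v\otimes e_2$ to $v\otimes e_2+Yv\otimes e_1$. These elements form the Siegel unipotent radical $N$. The *big cell* is $\{n(Y)(V\otimes e_2)\}\cong\mathfrak p$.

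**(Q4)** The Weil representation $\omega$ of $\mathrm O(W)\times\mathrm{Sp}(V)$ acts on $\mathcal S(\mathrm{End}V)$. The two copies of $\mathrm{Sp}(V)$ act by translation, $n(Y)$ multiplies by $\psi(\langle x^*x,Y\rangle)$, and the Weyl element of $\mathrm{SL}_2$ acts by Fourier transform.

By Rallis's theorem [MVW, Ch. 3, IV.7], the map $f\mapsto(g\mapsto\omega(g)f(0))$ identifies the coinvariants of the second factor with a submodule
$$R\subset J_q^0(q)\oplus J_q^1(q).$$
The function $f_0$ maps to a nonzero spherical vector in each summand.

**Definition.** A functional $\ell$ on a smooth $N$-module is *nilpotent* if, for every vector $v$, the Fourier transform of $Y\mapsto\ell(n(Y)v)$ is supported on the nilpotent cone of $\mathfrak p$.

This property is preserved by pulling back along $N$-maps and by passing to quotients.

## 3. Lagrangians as Kronecker modules

A Kronecker module is a linear map $A\to U\otimes F^2$. Its *defect* is $\dim A-\dim U$. We recall Kronecker's classification. The indecomposables are:

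- the preinjective modules $I_k$, of dimension $(k+1,k)$;
- the regular modules, of defect zero;
- the preprojective modules $P_k$, of dimension $(k-1,k)$.

The module $I_k$ is the $\mathrm{SL}_2$-equivariant map $\mathrm{Sym}^kF^2\to\mathrm{Sym}^{k-1}F^2\otimes F^2$. If the class of $M$ precedes that of $M'$ in the list, then $\mathrm{Hom}(M,M')=0=\mathrm{Ext}^1(M',M)$. Moreover
$$\dim\mathrm{Hom}(I_l,I_k)=\max(l-k+1,0),\qquad\dim\mathrm{Ext}^1(I_k,I_l)=\max(l-k-1,0).\tag{1}$$

Each Lagrangian $L\subset V\otimes F^2$ is a Kronecker module. The regular Lagrangians form an open set $\Lambda^{\rm reg}(V)$, which is the union of the $\mathrm{SL}_2$-translates of the big cell.

**Lemma 5.** For each $L\in\Lambda(V)$ there are compatible decompositions
$$V=U\oplus V_0\oplus U^*,\qquad L=A\oplus L_0\oplus A^\circ.$$
Here $U,U^*$ are dual isotropic subspaces, orthogonal to $V_0$. The module $A\subset U\otimes F^2$ is the preinjective part of $L$, the module $A^\circ\subset U^*\otimes F^2$ is its annihilator, and $L_0\in\Lambda^{\rm reg}(V_0)$.

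*Proof.* For a subspace $B\subset V$ put $d(B)=\dim(L\cap B\otimes F^2)-\dim B$. The smallest submodule of maximal defect is the preinjective part of $L$. The largest is the sum of the preinjective and regular parts. Their target spaces $U\subset U'$ are therefore the smallest and largest maximizers of $d$. Since $L=L^\perp$, we have $d(B^\perp)=d(B)$, so $U'=U^\perp$.

A decomposition of $L$ into its three parts gives $X\in\mathrm{End}(V)$ that preserves $L$ and acts by $1,0,-1$ on $U$, $U^\perp/U$, $V/U^\perp$. The adjoint $X^*$ preserves $L^\perp=L$. So $(X-X^*)/2\in\mathfrak{sp}(V)$ has the same properties as $X$. Its eigenspaces give the decomposition. ∎

Write $A\cong\bigoplus_{i=1}^mI_{k_i}$ with $1\le k_1\le\dots\le k_m$, and call $\mathbf k=(k_i)$ the *type* of $L$. Put
$$S_b=k_1+\dots+k_b,\qquad K=S_m=\dim U,\qquad 2t=\dim V_0.$$
Then $q=K+t$. For generic $e\in F^2$ we have $\dim(L\cap V\otimes e)=m$, so $L\in\Lambda^{m\bmod2}$.

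Let $\Sigma_{\mathbf k}$ be the set of Lagrangians of type $\mathbf k$. The corresponding pairs $(U,A)$ form one $\mathrm{Sp}(V)$-orbit. The Lagrangians with given $(U,A)$ form an affine bundle over $\Lambda^{\rm reg}(U^\perp/U)$. By Lemma 5, the unipotent radical of $\mathrm{Stab}(U)$ is transitive on its fibres. Hence $\Sigma_{\mathbf k}$ is a submanifold, and
$$\mathrm{Sp}(V)\times\Lambda^{\rm reg}(V_0)\to\Sigma_{\mathbf k},\qquad(g,L_0)\mapsto g(A\oplus L_0\oplus A^\circ)\tag{2}$$
is a surjective submersion.

For $\kappa\ge0$ the function
$$h_\kappa(L)=\dim\mathrm{Hom}(I_\kappa,L)=\sum_i\max(\kappa+1-k_i,0)=\max_{0\le b\le m}\big(b(\kappa+1)-S_b\big)$$
is upper semicontinuous. Write $\mathbf k\preceq\mathbf k'$ if $h_\kappa(\mathbf k)\le h_\kappa(\mathbf k')$ for all $\kappa$. This is a partial order, and the Lagrangians of type $\preceq\mathbf k'$ form an open set. The relation $\mathbf k\preceq\mathbf k'$ implies $m\le m'$. When $m=m'$, it says that $S_b\ge S_b'$ for all $b$.

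A *leading type* of a functional $\ell$ on $J_q^\epsilon(a)$ is a minimal type occurring in its support.

**Lemma 6.** Let $\delta\in\mathbb Z$. Let $\ell$ be a $\Gamma$-invariant nilpotent functional on $J_q^\epsilon(q+\delta)$, with a leading type $\mathbf k$.

**(a)** If the value $k$ occupies exactly the positions $b+1,\dots,b'$ of $\mathbf k$, then
$$k=\delta+(b+b'+1)/2.\tag{3}$$
In particular $K=\Delta(m)+\delta m$.

**(b)** There is a nonzero $\mathrm{Sp}(V_0)\times\mathrm{SL}_2$-invariant functional $D$ on compactly supported sections of $\mathcal L^{t+m+\delta}$ over $\Lambda^{\rm reg}(V_0)$. Its restriction to the big cell has Fourier transform supported on the nilpotent cone.

*Proof.* Put $a=q+\delta$ and $\Sigma=\Sigma_{\mathbf k}$. On the open set of types $\preceq\mathbf k$, the functional $\ell$ is supported on $\Sigma$. There it is a nonzero invariant generalized section of $\mathcal L^{-a}\otimes\mathrm{Dens}(\Sigma)$. By (2), it has a nonzero restriction $D$ to the slice $\Lambda^{\rm reg}(V_0)$.

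At a point $L$ of the slice, the stabilizer in $\mathfrak{sp}(V)$ is $\mathfrak{sp}(V_0)_{L_0}\oplus\mathfrak s$, where
$$\mathfrak s=\mathrm{End}(A)\oplus\mathrm{Hom}(L_0,A)\oplus\mathrm{Hom}(A^\circ,A)^{\rm sym}.$$
These are spaces of module maps. The normal space to the slice in $\Sigma$ is $\mathfrak{sp}(V)/(\mathfrak{sp}(V_0)\oplus\mathfrak s)$. So the group elements considered below act on the fibre of our line bundle by
$$|\det L|^{-a}\,|\det L_0|^{2t-1}\,|\det\mathfrak s|.\tag{4}$$

We need two descriptions of the summands of $\mathfrak s$. First, write $I_k=(A_k\subset U_k\otimes F^2)$. Since $\mathrm{Ext}^1(L_0,I_k)=0$, there is an exact sequence
$$0\to\mathrm{Hom}(L_0,I_k)\to V_0^*\otimes U_k\to L_0^*\otimes\big(U_k\otimes F^2/A_k\big)\to0.\tag{5}$$
Its first term thus has dimension $2t$. Second, in monomial bases, $\mathrm{Hom}(I_l^\circ,I_k)$ is the space of $k\times l$ Hankel matrices. It has dimension $k+l-1$, and its elements are symmetric when $k=l$.

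*(a)* Fix $i$ with $k_i=k$. Consider the cocharacter of $\mathrm{Sp}(V)$ that scales the $i$th summand of $U$, and scales its dual inversely. It fixes the slice pointwise, so (4) must be trivial on it. Its weight on $\det L$ is $(k+1)-(k-1)=2$. Its weight on $\det\mathfrak s$ is
$$\sum_{j\ne i}\big(k_j-k+\mathrm{sgn}(k_j-k)\big)+2t+\sum_{j\ne i}(k+k_j-1)+2(2k-1)=2q+2k-1-b-b'.$$
Setting this equal to $2a$ gives (3).

*(b)* Let $\mathrm{SL}_2$ act simultaneously on $F^2$, on $U=\bigoplus\mathrm{Sym}^{k_i-1}F^2$ and on $U^*$. This action preserves the slice. By (5), $\det\mathfrak s\cong(\det L_0)^{K-m}$ equivariantly under $\mathrm{Sp}(V_0)\times\mathrm{SL}_2$. Thus (4) makes $D$ an invariant functional on sections of $\mathcal L^{a-K+m}=\mathcal L^{t+m+\delta}$.

Let $\mu$ be the Fourier transform of $D$ on the big cell $\mathfrak p(V_0)$. It is homogeneous, by invariance under the diagonal torus of $\mathrm{SL}_2$. We show that it has nilpotent support.

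Near $L=A\oplus(V_0\otimes e_2)\oplus A^\circ$ choose a chart
$$(Z,X,Y_0)\mapsto\exp(Z)\exp(X)\,n(Y_0)L,\qquad Y_0\in\mathfrak p(V_0),$$
in which $\Sigma=\{Z=0\}$. Here $X$ and $Z$ range over subspaces of $\mathfrak{sp}(V)$ and $\mathfrak{so}(W)$ whose elements have zero diagonal block on $V_0\otimes F^2$. Near the origin, $\ell$ is a nonzero multiple of $\delta_0(Z)\otimes dX\otimes D(Y_0)$.

Let $\xi$ range over a compact open subset $\Omega\subset\mathfrak p(V_0)$ without nilpotent elements. For large $z\in F$, let $\Phi$ be $\psi(z^3\langle\xi,Y_0\rangle)$ times the characteristic function of the ball of radius $|z|^{-2}$ in the chart.

Suppose $Y\in\mathfrak p(V)$ has norm at most a small constant times $|z|^{-2}$. Then $n(Y)$ preserves this ball. It changes $Y_0$ by the $V_0$-block of $Y$, up to $O(|z|^{-4})$. Hence
$$n(Y)\Phi=\psi(-z^3\langle\xi,Y\rangle)\Phi.$$
So the Fourier transform of $Y\mapsto\ell(n(Y)\Phi)$ is supported within $O(|z|^2)$ of $\pm z^3\xi$. For large $z$ this misses the nilpotent cone, uniformly in $\xi\in\Omega$. Therefore $\ell(\Phi)=0$.

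By homogeneity, this says that $\mu$ vanishes on the characteristic function of the ball about $\xi$ of radius a constant times $|z|^{-1}$. This holds for all $\xi\in\Omega$ and all large $z$, so $\mu|_\Omega=0$. ∎

## 4. The regular part

**Lemma 7.** Let $\dim V=2t>0$ and $c\in\mathbb Z$. Let $D$ be a nonzero $\Gamma$-invariant functional on compactly supported sections of $\mathcal L^{t+c}$ over $\Lambda^{\rm reg}(V)$. Suppose its restriction to the big cell has Fourier transform $\mu$ supported on the nilpotent cone. Then
$$t=jc+\Delta(j)\quad\text{for some odd }j\ge1.$$

*Proof.* Put $a=t+c$. Write $D(\varphi)=\mu(\hat\varphi)$, where $\hat\varphi(\eta)=\int\varphi(Y)\psi(-\langle\eta,Y\rangle)\,dY$. The distribution $\mu$ is nonzero and homogeneous. Choose $\xi$ whose orbit is open in $\mathrm{supp}\,\mu$. Near $\xi$, the distribution $\mu$ is a nonzero invariant measure on that orbit.

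Let $h$ be a Jacobson–Morozov cocharacter of $\mathrm{Sp}(V)$ for $\xi$, so $\mathrm{Ad}\,h(\tau)\xi=\tau^2\xi$. Define
$$w(\xi)=\sum_i(1+d_i/2),$$
where the $d_i$ are the weights of $h$ on the centralizer $\mathfrak z$ of $\xi$ in $\mathfrak p$.

Let $V=V'\oplus V''$ be any $\xi$-stable orthogonal decomposition, with dimensions $2t'$ and $2t''$. Use primes for the objects attached to the two summands. We claim that
$$w(\xi')-at'=w(\xi'')-at''.\tag{6}$$

*Step 1: a scaling limit of $D$.* Let $s\in\mathfrak p$ be the projection onto $V''$. For $\varphi\in\mathcal S(\mathfrak p)$ put
$$\varphi_z(Y)=\varphi\big(z(Y-s)\big)\,\psi\big(z^2\langle\xi,Y-s\rangle\big).$$
Its Fourier transform is $|z|^{-\dim\mathfrak p}\,\psi(-\langle\eta,s\rangle)\,\hat\varphi\big((\eta-z^2\xi)/z\big)$.

Let $\mathfrak m=\mathfrak m'\oplus\mathfrak m''\oplus\mathfrak m_\times$ be a complement to the centralizer of $\xi$ in $\mathfrak{sp}(V)$, split into diagonal and off-diagonal blocks. Substitute $\eta=z^2\mathrm{Ad}(\exp(X/z))\xi$ with $X\in\mathfrak m$. Since $\langle\xi,s\rangle=0$ and $[\xi,s]=0$, for all large $z$ we get $D(\varphi_z)=C(z)D_\infty(\varphi)$. Here $C(z)\ne0$ is independent of $\varphi$, and
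$$D_\infty(\varphi)=\int_{\mathfrak m}\hat\varphi([X,\xi])\,\psi\big(\tfrac12\langle[X,\xi],[X,s]\rangle\big)\,dX.$$

The phase depends only on the $\mathfrak m_\times$-component of $X$. Its polar form is $\langle[X,\xi],[X_1,s]\rangle$, which is symmetric because $[\xi,s]=0$. This form is nondegenerate on $\mathfrak m_\times$, because $[\,\cdot\,,s]$ maps the off-diagonal part of $\mathfrak{sp}(V)$ onto the off-diagonal part $\mathfrak p_\times$ of $\mathfrak p$.

Integration over $\mathfrak m'\oplus\mathfrak m''$ therefore gives a Haar measure on $\mathfrak z'\oplus\mathfrak z''$. The Gaussian integral over $\mathfrak m_\times$ gives a nowhere vanishing, locally constant function on $\mathfrak p_\times$. So near $0$, the distribution $D_\infty$ is a nonzero multiple of Haar measure on $\mathfrak z'\oplus\mathfrak z''\oplus\mathfrak p_\times$.

*Step 2: a symmetry of the limit.* Let $g\in\mathrm{SL}_2$ act by $\tau^{-1}$ on $e_2$ and by $\tau$ on $e_1+e_2$. It fixes the Lagrangian $V'\otimes e_2\oplus V''\otimes(e_1+e_2)$, which is the point $s$ of the big cell. It acts on the fibre of $\mathcal L^a$ there by $|\tau|^{2a(t''-t')}$. Its derivative at $s$ is $\tau^2$, $\tau^{-2}$, $1$ on $\mathfrak p(V')$, $\mathfrak p(V'')$, $\mathfrak p_\times$ respectively.

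Put $\gamma=(h'(\tau)h''(\tau)^{-1},g)\in\Gamma$, and let $B$ be its derivative at $s$. Then $B$ preserves the linear form $\langle\xi,\cdot\rangle$. Its determinant on $\mathfrak z'\oplus\mathfrak z''\oplus\mathfrak p_\times$ is $\tau^{2w(\xi')-2w(\xi'')}$.

If $\varphi$ has sufficiently small support, the higher-order terms of $\gamma$ do not affect the phase of $\varphi_z$. Hence, for large $z$,
$$\gamma\varphi_z=|\tau|^{2a(t''-t')}(\varphi\circ B^{-1})_z.$$
Applying $D$ proves (6).

*Step 3: the partition of $\xi$.* Taking $V''=0$ in (6) gives $w(\xi)=at$.

Let $\lambda$ be the partition of $\xi$, and let $V''$ correspond to one part $j=\lambda_i$. Then $\mathfrak z''=F[\xi'']$, so $w(\xi'')=\Delta(j)$. As an $\mathfrak{sl}_2$-module, $V'\otimes V''\cong\mathfrak p_\times$ has dimension $4t'j$ and has $4\sum_{l\ne i}\min(\lambda_l,j)$ irreducible summands. A summand of dimension $d$ contributes $(d+1)/2$ to $w(\xi)$. Thus
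$$at=w(\xi')+\Delta(j)+2t'j+2\sum_{l\ne i}\min(\lambda_l,j).$$
Eliminating $w(\xi')$ by (6) gives
$$c=\sum_l\min(\lambda_l/j,1)-\frac{j+1}2.$$

The right side is strictly decreasing in $j$, so all parts of $\lambda$ are equal. Then $c=t/j-(j+1)/2$, and $t/j$ is an integer. So $j$ is odd and $t=jc+\Delta(j)$. ∎

## 5. Uniqueness on the degenerate principal series

**Proposition 8.** Let $n\ge1$ and $\delta\in\{0,-1\}$. Let $E^\epsilon_\delta$ be the space of $\Gamma$-invariant nilpotent functionals on $J_n^\epsilon(n+\delta)$.

**(a)** If $n$ is not triangular, then $E^\epsilon_\delta=0$.

**(b)** If $n=\Delta(r)$ and $\epsilon\equiv r-\delta\pmod2$, then $\dim E_\delta^\epsilon\le1$. This space is zero if $(r,\delta)=(1,-1)$.

*Proof.* Let $\ell\in E_\delta^\epsilon$ be nonzero.

*Step 1: the possible leading types.* For a leading type put $c=m+\delta\ge-1$. Lemma 6(a) gives $K=\Delta(c)$. If $t=0$, then $n=\Delta(c)$. If $t>0$, Lemmas 6(b) and 7 give
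$$n=\Delta(c)+jc+\Delta(j)=\Delta(c+j)\quad\text{with }j\text{ odd}.$$
This proves (a). In case (b) we have $c\equiv r\pmod2$. So every leading type has $t=0$ and $m=r-\delta$.

Call a type with this $m$ *admissible* if it satisfies (3). It is determined by the multiplicities $(m_1,m_2,\dots)$ of its distinct values. These form a composition of $m$ into odd parts, with $m_1\ge3$ if $\delta=-1$. Every such composition gives an admissible type. There is none when $(r,\delta)=(1,-1)$.

Call the partial sums of the composition its *break points*. By (3) and the strict convexity of $\Delta$, an admissible type satisfies
$$S_b\ge\Delta(b)+\delta b,\quad\text{with equality exactly at the break points.}\tag{7}$$

Let $\mathbf c_0$ be the lexicographically smallest admissible composition. It is $(1,\dots,1)$ if $\delta=0$, and $(3,1,\dots,1)$ if $\delta=-1$. We show that $\mathbf c_0$ is the only leading type of $\ell$. This proves (b): restriction to the open set of types $\preceq\mathbf c_0$ then embeds $E_\delta^\epsilon$ in the invariant functionals on the single orbit $\Sigma_{\mathbf c_0}$.

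Let $\mathbf c=(m_1,m_2,\dots)$ be the lexicographically largest leading composition, and suppose $\mathbf c\ne\mathbf c_0$. Let $i$ be the first index at which they differ. Put $j=m_i-2$ and
$$\mathbf c'=(m_1,\dots,m_{i-1},\,j,1,1,\,m_{i+1},\dots).$$
This composition is admissible. We obtain a contradiction near $\Sigma_{\mathbf c'}$.

*Step 2: a slice.* Let $Z$ be the set of Lagrangians with $t=0$ and the given $m$. As in §3, it is a submanifold, fibred in unipotent orbits over the pairs $(U,A)$. Here $A$ ranges over an open subset of a Grassmannian. Any point of $\mathrm{supp}\,\ell$ of type $\preceq\mathbf c'$ lies in $Z$, because its type is also $\succeq$ some leading type.

Let $M=\bigoplus_pB_p$ be the preinjective module of type $\mathbf c'$, with isotypic blocks $B_p$ in increasing order of index. Let $G'=\prod_p\mathrm{GL}(m'_p)$ act on their multiplicity spaces. In the space of modules with this dimension vector, choose a $G'$-stable complement to the tangent space of the orbit of $M$. By (1) it has the form
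$$\mathcal Y=\bigoplus_{p<p'}\mathcal Y_{pp'},\qquad\mathcal Y_{pp'}\cong\mathrm{Ext}^1(B_p,B_{p'}).$$

A central cocharacter of $G'$ contracts $\mathcal Y$ to $0$. So any $G'$-stable open condition that holds at $0$ holds on all of $\mathcal Y$. In particular, each module $M_y=M+y$ is preinjective of type $\preceq\mathbf c'$, and
$$\mathrm{Sp}(V)\times\mathcal Y\to Z,\qquad(g,y)\mapsto g(M_y\oplus M_y^\circ)$$
is a submersion.

Hence $\ell$ restricts to a distribution $T$ on $\mathcal Y$, whose support is the preimage of $\mathrm{supp}\,\ell$. Its character under $G'$ is given by (4) at $\mathbf c'$. This character is trivial, since $\mathbf c'$ satisfies (3). So $T$ is $G'$-invariant.

*Step 3: a splitting criterion.* Let $b$ be a break point of $\mathbf c'$. Write $y=y_0+y_\times$, where $y_\times\in\mathcal Y_\times$ collects the components that join blocks on opposite sides of $b$. We claim that $S_b(M_y)=S_b(\mathbf c')$ implies $y_\times=0$.

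There is an exact sequence $0\to M''\to M_y\to M'\to0$, with $M'\oplus M''=M_{y_0}$. The module $M'$ deforms the first $b$ summands of $M$. Let $\kappa$ be the largest of their indices. By semicontinuity of $h_{\kappa-1}$ and $h_\kappa$, all indices of $M'$ are $\le\kappa$ and all indices of $M''$ are $>\kappa$.

Let $M_1\subset M_y$ be the sum of $b$ summands of smallest index. By assumption it has the same dimension vector as $M'$. So the kernel and cokernel of $M_1\to M'$ have equal dimension vectors.

Now consider the additive function $(\kappa+\frac12)\cdot\mathrm{defect}-\dim(\text{target})$. By (1), it is negative on nonzero submodules of $M''$ and positive on nonzero quotients of $M'$. Hence the kernel and cokernel vanish, and the sequence splits.

Thus $y_\times$ lies in the kernel of $\mathcal Y_\times\to\mathrm{Ext}^1(M',M'')$. At $y_0=0$ this map is bijective and $\mathrm{Hom}(M',M'')=0$. Together these form an open condition, so they hold for all $y_0$. Therefore $y_\times=0$.

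*Step 4: the support of $T$.* For some $k$, the three new blocks of $\mathbf c'$ are
$$I_{k-1}^{\oplus j},\qquad I_{k+(j-1)/2},\qquad I_{k+(j+1)/2}.$$
They replace the block $I_k^{\oplus(j+2)}$ of $\mathbf c$. By (1), $\mathcal Y_{i+1,i+2}=0$ and
$$\mathcal Y_1:=\mathcal Y_{i,i+1}\oplus\mathcal Y_{i,i+2}\cong\mathrm{Mat}_j(F).$$
The $i$th factor $\mathrm{GL}_j$ of $G'$ acts on $\mathcal Y_1$ by right multiplication. Let $\mathcal Y_2$ be the subspace of $\mathcal Y$ fixed by this factor.

Let $y\in\mathrm{supp}\,T$. Its type lies between some leading type $\mathbf c''$ and $\mathbf c'$. By (7), every break point $b$ of $\mathbf c''$ is a break point of $\mathbf c'$ and satisfies $S_b(M_y)=S_b(\mathbf c')$. By Step 3, $y$ has no component across any such $b$.

By the choice of $\mathbf c$, the composition $\mathbf c''$ begins with $m_1,\dots,m_{i-1}$, and its next part is $j$ or $j+2$. In the first case $y\in\mathcal Y_2$. In the second case $\mathbf c''$ coarsens $\mathbf c$, hence equals $\mathbf c$ by maximality, and $y\in\mathcal Y_1$. So
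$$\mathrm{supp}\,T\subset\mathcal Y_1\cup\mathcal Y_2.$$

The module $I_k^{\oplus(j+2)}$ has no self-extensions, so its orbit is open and dense. The space $\mathcal Y_1$ is a transversal slice for the sum of the three new blocks. So the $y\in\mathcal Y_1$ of type $\mathbf c$ form a nonempty $\mathrm{GL}_j$-stable Zariski open set. This set contains the invertible matrices. Since $\Sigma_{\mathbf c}\subset\mathrm{supp}\,\ell$, they lie in $\mathrm{supp}\,T$.

*Step 5: the obstruction.* View $T$ as a distribution on $\mathcal Y_1\oplus\mathcal Y_2$, and pair it with the characteristic function of a lattice in $\mathcal Y_2$. We obtain a right-$\mathrm{GL}_j(F)$-invariant distribution $T_1$ on $\mathrm{Mat}_j(F)$. Its restriction to $\mathrm{GL}_j(F)$ is a nonzero multiple of Haar measure.

For a lattice $\varpi\mathfrak o^j\subset Q\subset\mathfrak o^j$, let $\chi_Q$ be the characteristic function of the matrices with all rows in $Q$. Let $\nu(Q)$ be the Möbius function of the interval $[Q,\mathfrak o^j]$. Nakayama's lemma and Möbius inversion give
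$$\mathbf 1_{\mathrm{GL}_j(\mathfrak o)}=\sum_Q\nu(Q)\chi_Q,\qquad\sum_Q\nu(Q)=0.$$
The $\chi_Q$ are translates of one another, so $T_1(\mathbf 1_{\mathrm{GL}_j(\mathfrak o)})=0$. This is a contradiction. ∎

**Proposition 9.** In case (b) of Proposition 8, an element of $E_\delta^\epsilon$ that vanishes on the spherical vector is zero.

*Proof.* Call a functional *basic* if it is $\Gamma$-invariant, nilpotent, and nonzero on the spherical vector. By Proposition 8, it suffices to construct a basic functional when $(r,\delta)\ne(1,-1)$.

For $0\le c\le r$ put $q_c=\Delta(r)-\Delta(c)$. For $c<r$ we have $q_c>c$, and we let $\sigma_c$ be the spherical quotient of $J_{q_c}^\epsilon(q_c+c)$ given by (Q3). We construct a basic functional on $\sigma_c$ by descending induction on $c$.

For $c=r-1$ we have $q_c+c=2q_c-1$. So $\sigma_c$ is the trivial representation, and there is nothing to prove.

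Let $c\le r-2$. Put $q=q_c$, $q'=q_{c+2}$ and $a=q-c-1=q'+c+2$. In a symplectic space $V$ of dimension $2q$, choose a standard isotropic subspace $U$ of dimension $q-q'=2c+3$. The Lagrangians containing $U\otimes F^2$ form $\Lambda(U^\perp/U)$. Restriction to them gives a map
$$J_q^\epsilon(a)\to J_{q'}^{\epsilon+1}(a)$$
that preserves spherical vectors.

If $q'>0$, compose this map with the basic functional on the quotient $\sigma_{c+2}$. If $q'=0$, take $\epsilon=1$, so that the target is $\mathbb C$. Call the resulting functional $\ell_U$.

The functional $\ell_U$ is $\mathrm{SL}_2$-invariant. The stabilizer of $U$ in $\mathrm{Sp}(V)$ acts on it by $|\det_U|^{2a}$. This is the modulus character of that parabolic subgroup, because $2a=2q-\dim U+1$. So the average of $\ell_U$ over $\mathrm{Sp}_{2q}(\mathfrak o)$ is $\Gamma$-invariant, and it is nonzero on the spherical vector.

To check nilpotence, let $\mathfrak p_U=\{Y\in\mathfrak p:YU\subset U\}$. For $Y\in\mathfrak p_U$, the element $n(Y)$ acts on restricted sections through the operator that $Y$ induces on $U^\perp/U$. So the Fourier transform of $Y\mapsto\ell_U(n(Y)\Phi)$ is supported on elements $\xi'+\xi''$, with $\xi'\in\mathfrak p(U^\perp/U)$ nilpotent and $\xi''\in\mathfrak p_U^\perp$. Each such $\xi''$ is strictly triangular for the flag $U\subset U^\perp\subset V$, so $\xi'+\xi''$ is nilpotent. Thus $\ell_U$ and its average are nilpotent.

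We now have a basic functional on $J_q^\epsilon(q-c-1)$. Restricting it to the submodule $\sigma_c$ completes the induction.

For $\delta=0$, pull back the basic functional on $\sigma_0$. For $\delta=-1$, use the functional on $J_n^\epsilon(n-1)$ built at $c=0$. If $r=2$ the construction requires $\epsilon=1$, which is the parity in Proposition 8(b). ∎

## 6. Proof of Theorem 3

Let $T\in\mathcal B_n$. The function $\mathrm{tr}(x^*x)$ vanishes on the supports of $T$ and of its Fourier transform. By (Q4), both unipotent subgroups of $\mathrm{SL}_2(F)$ therefore fix $T$. So $T$ is a $\Gamma$-invariant nilpotent functional on $R$. Conversely, every such functional lies in $\mathcal B_n$.

Choose $\epsilon\equiv r$ if $n=\Delta(r)$, and choose $\epsilon$ arbitrarily otherwise. By (Q3) the spherical vector generates $J_n^\epsilon(n)$. Hence there is an exact sequence
$$0\to R'\to R\to J_n^\epsilon(n)\to0,\qquad R'=R\cap J_n^{\epsilon+1}(n).$$

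We check that $R'\ne J_n^{\epsilon+1}(n)$, or equivalently that $R\ne J_n^0(n)\oplus J_n^1(n)$. A functional on $R$ invariant under $\mathrm{GL}_{2n}(\mathfrak o)\ltimes N$ is an $\mathrm{Sp}(V)\times\mathrm{GL}_{2n}(\mathfrak o)$-invariant distribution on $\{x:x^*x=0\}$. This set has $n+1$ orbits, indexed by rank. So such functionals span a space of dimension at most $n+1$. For $J_n^0(n)\oplus J_n^1(n)$, the geometric lemma gives dimension $2n+1$, one for each value of $\dim(L\cap V\otimes e_1)$.

By (Q3), $R'$ is therefore zero or the irreducible nonspherical submodule. In either case it is a quotient of $J_n^{\epsilon+1}(n-1)$ in which the spherical vector maps to zero. Propositions 8 and 9 with $\delta=-1$ give $T|_{R'}=0$.

Hence $\mathcal B_n=E_0^\epsilon$. The theorem now follows from Propositions 8 and 9 with $\delta=0$, together with the basic functional constructed in the proof of Proposition 9. ∎

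## 7. Descent

We use the following elementary fact. If two involutions each fix the invariant distributions on their own space, then their product fixes the invariant distributions on the product space. All stabilizers in the Frobenius descents below are unimodular.

**Proof of Theorem 2.** We use induction on $n$. Call an invariant distribution *odd* if $x\mapsto x^*$ negates it. We must show that odd distributions vanish.

Localize along the characteristic polynomial of $x^*x$, and consider a fibre other than $\mathcal N$. The Fitting decompositions of $x^*x$ and $xx^*$ are orthogonal and vary continuously on this fibre. By Frobenius descent we may take both to be a fixed decomposition $V=V'\oplus V''$ with $V'\ne0$. Then $x=x'\oplus x''$, with $x'$ invertible and $x''^*x''$ nilpotent.

The adjoint preserves the orbit of $x'$ by (Q1), since $x'x'^*$ and $x'^*x'$ are similar. So (Q2) applies to the first factor, and the induction hypothesis applies to the second. The fibre carries no odd distribution.

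Every odd distribution $T$ is therefore supported on $\mathcal N$. Its Fourier transform is also odd, so $T\in\mathcal B_n$. Since $f_0(x^*)=f_0(x)$, we have $T(f_0)=0$. Theorem 3 gives $T=0$. ∎

**Proof of Theorem 1.** Put $V=V_1\oplus V_2$, $G=\mathrm{Sp}(V)$ and $H=\mathrm{Sp}(V_1)\times\mathrm{Sp}(V_2)$. The space $G/H$ is the set of involutions in $G$ with a given trace. Bi-$H$-invariant distributions on $G$ correspond to $G$-invariant distributions on $G/H\times G/H$, and inversion corresponds to the flip.

We show that the flip fixes every $G$-invariant distribution on pairs $(s_1,s_2)$ of involutions with equal traces.

Localize along the characteristic polynomial of $u=s_1s_2$. Write $V=V_+\oplus V_-\oplus V_\circ$, where $V_\pm$ is the generalized $\pm1$-eigenspace of $u$ and $V_\circ$ is their orthogonal complement. Each summand is stable under $s_1$ and $s_2$. By Frobenius descent we may treat the three summands separately.

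*On $V_+$.* The involution $s_0=u^{-1/2}s_1$ interchanges $s_1$ and $s_2$ by conjugation. So every orbit is flip-stable, and (Q2) applies.

*On $V_\circ$.* The involutions $s_1$ and $s_2$ have no common eigenvector. So the $(-1)$-eigenspace of $s_2$ is the graph of an isomorphism $x$ from the $(-1)$-eigenspace of $s_1$ to its $(+1)$-eigenspace. By (Q1), the orbit of the pair is determined by the similarity class of $x^*x$.

On the source of $x$ we have $(s_1+s_2)^2=4(1+x^*x)^{-1}$. So the orbit is determined by the $\mathrm{GL}(V_\circ)$-conjugacy class of the pair. The invertible operator $s_1+s_2$ interchanges $s_1$ and $s_2$ by conjugation. Again every orbit is flip-stable.

*On $V_-$.* Applying the first construction to $(s_1,-s_2)$, we write uniquely
$$s_1=e^Xs_0,\qquad s_2=-e^{-X}s_0.$$
Here $s_0$ is an involution, and $X\in\mathfrak{sp}(V_-)$ is nilpotent and anticommutes with $s_0$. The traces of $s_1$ and $s_2$ agree on the other two summands, so $\mathrm{tr}\,s_0=0$. The flip is $(s_0,X)\mapsto(-s_0,-X)$.

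By Frobenius descent, fix $s_0=\mathrm{diag}(1,-1)$ on $V_-=V'\oplus V'$. Then
$$X=\begin{pmatrix}0&x\\-x^*&0\end{pmatrix}\quad\text{with }x^*x\text{ nilpotent}.$$
The flip, followed by the exchange of the two copies of $V'$, is $x\mapsto x^*$. So Theorem 2 applies.

By (Q2), $\dim\mathrm{Hom}_H(\pi,\mathbb C)\cdot\dim\mathrm{Hom}_H(\pi^\vee,\mathbb C)\le1$. The contragredient $\pi^\vee$ is the twist of $\pi$ by any similitude of multiplier $-1$ [MVW, Ch. 4, II.1]. We may choose one that preserves $V_1$ and $V_2$, so the two dimensions are equal. ∎

## 8. Proof of Theorem 4

Let $E/F$ be the unramified quadratic extension. Then $-1$ is a norm and $\varpi$ is not. Give $V=E^2$ the symplectic form $\mathrm{tr}_{E/F}\det(v,v')$. Let $G=\mathrm{GSp}(V)$, with multiplier $\lambda$. Choose $\iota\in E^\times$ with $\bar\iota=-\iota$, and define
$$\theta(g)=\lambda(g)^{-1}\iota g\iota^{-1}.$$

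This is an involution of $G$. A fixed point is either $E$-linear of multiplier $1$ or conjugate-linear of multiplier $-1$. So
$$H=G^\theta(F)=H_0\rtimes\langle w\rangle,\qquad H_0=\mathrm{SL}_2(E),\qquad w(v_1,v_2)=(\bar v_1,-\bar v_2).$$

*The pair is good.* The coset $gH_0$ is determined by $\lambda(g)$ and $g\iota g^{-1}$. The latter is self-adjoint and traceless. So it equals $\tau\iota+y$, where
$$\tau=\tau(g)=\tfrac14\mathrm{tr}(g\iota g^{-1}\iota^{-1}),$$
and $y$ is conjugate-linear and self-adjoint with $y^2=(1-\tau^2)\iota^2$.

The operator $y$ is equivalent to the Hermitian form $\iota\det(yv,v')$. The determinant of this form is a fixed nonzero multiple of $y^2$. Binary Hermitian forms with the same nonzero determinant are $\mathrm{SL}_2(E)$-equivalent. A degenerate nonzero form has $0$ in the closure of its orbit. Hence a closed $H_0$-double coset is determined by $(\tau,\lambda)$.

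Both $\tau$ and $\lambda$ are invariant under $g\mapsto\theta(g^{-1})$. So this map preserves each closed $H_0$-double coset. A closed $H$-double coset is a finite union of translates of a closed $H_0$-double coset, and is therefore preserved too.

*Multiplicity at least two.* Let $E'$ be $E$ with its norm form. Let $\pi$ be the space of $\mathrm O(E')$-invariants in the Weil representation of $\mathrm{Sp}(V)\times\mathrm O(E')$. Since $\mathrm O(E')$ is compact, $\pi$ is irreducible and unitary [MVW, Ch. 3, IV.4].

The restriction of this Weil representation to $H_0$ is the Weil representation of $\mathrm{SL}_2(E)$ on $\mathcal S(E'\otimes_FE)$. The space $E'\otimes_FE$ is a hyperbolic plane over $E$. Integration over an isotropic $E$-line is $H_0$-invariant, and it is positive on the characteristic function of an $\mathrm O(E')$-stable lattice. So $\mathrm{Hom}_{H_0}(\pi,\mathbb C)\ne0$.

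Twisting $\pi$ by $g\in G$ scales the norm form by $\lambda(g)$, up to squares. The nondegenerate characters of the Siegel unipotent radical that occur in the twist determine the isometry class of the scaled form. Thus $\pi^g\cong\pi$ exactly when $\lambda(g)$ is a norm. In particular $\pi^w\cong\pi$, while $\pi^d\not\cong\pi$ for $d=\mathrm{diag}(1,\varpi)$.

Extend $\pi$ unitarily to the finite-index subgroup $F^\times\mathrm{Sp}(V)$, and induce to $G$. Let $\Pi$ be an irreducible constituent. Its restriction to $\mathrm{Sp}(V)$ is $\Pi_1\oplus\Pi_2$, with nonzero isotypic parts of types $\pi$ and $\pi^d$. The element $w$ preserves each part, and $d$ exchanges them.

The involution $w$ normalizes $H_0$. So there is a nonzero $H_0$-invariant functional $\ell$ that vanishes on $\Pi_2$ and satisfies $\ell\circ w=\pm\ell$. After twisting $\Pi$ by a unitary character of $\lambda$, we may assume the sign is $+$.

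The element $d$ normalizes $H_0$ and commutes with $w$. Hence $\ell\circ d$ is also $H$-invariant, and it vanishes on $\Pi_1$. Therefore $\dim\mathrm{Hom}_H(\Pi,\mathbb C)\ge2$.

The same bound holds for $\Pi^\vee\cong\bar\Pi$. By (Q2), this good pair is not a GK-pair. By [AG1, Theorem 7.4.5], one of its descendants is not regular. ∎
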